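\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Pointwise Bound for Extensions with Prescribed Ramification:\\ Function Fields of Arbitrary Degree}
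\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the number of degree $d$ extensions of $\Fq(t)$ with prescribed ramification, uniformly in $d$ and $q$. If the discriminant has degree $b$, there are at most $q^{O((b+d)\log d/\log(2+b/d))}$ of them. The implied constant is absolute and wild ramification is allowed. It follows that over a fixed finite field, a curve of genus $g\ge 2$ and gonality $\gamma$ has at most $(m!)^{O(g/\log(2+g/\gamma))}$ \'etale covers of degree $m$ as $m\to\infty$, where the geometric fundamental group gives only $(m!)^{O(g)}$. This is a non-abelian form of the $\ell$-torsion conjecture over function fields in which the degree is unrestricted.
\end{abstract}

\section{Introduction}
Our starting point is the following conjecture of Brumer--Silverman, Duke and Zhang \cite{BS96,Duk98,Zha05}.

\begin{conjecture}[$\ell$-torsion Conjecture]\label{conj}
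Fix a global field $k$ and integers $d,\ell>1$. Then $|\Cl_F[\ell]|=O_{\epsilon}(\Disc(F)^{\epsilon})$ as $F/k$ ranges over separable extensions of degree $d$.
\end{conjecture}

It was posed for number fields. For a function field, $\Cl_F$ denotes the group of divisor classes of degree zero. Over number fields, Ellenberg and Venkatesh \cite{EV07} saved a power over the class number under GRH. Wang \cite{Wan20a,Wan20b} did so unconditionally for non-cyclic elementary abelian extensions and for many nilpotent ones. Frei, Sofos and Widmer \cite{FSW26} derive pointwise savings from a zero-free half-plane, and such half-planes were announced in \cite{Ope26,Liu26}. All of these exponents are far from zero.

By class field theory, Conjecture \ref{conj} says that few abelian extensions of $F$ of a given degree are unramified. Its non-abelian form asks how many fields can have the same ramification; see \cite{Duk98,PTW21}. We study this question over $k=\Fq(t)$ without bounding the degree. For $a\in\PP^1(\Fb)$, let $k_a$ be the completion of $\Fb(t)$ at $a$.

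\begin{definition}
Two finite separable extensions $L,L'$ of $k$ have the same \emph{ramification type} if $L\otimes_k k_a\simeq L'\otimes_k k_a$ as $k_a$-algebras for every $a\in\PP^1(\Fb)$.
\end{definition}

The type determines the degree $d$ of the extension and the degree $b$ of its discriminant divisor. A tame type is just a list of ramification indices. Counting branch cycles shows that a tame type contains at most
\begin{equation}\label{eqn:trivial}
d^{O(b+d)}
\end{equation}
fields. We regard (\ref{eqn:trivial}) as the \emph{trivial bound}, because it counts all covers over $\Fb$ whether or not they descend to $\Fq$. The homological methods of \cite{EVW16,ETW17} give strong results on average over the branch locus, but they need $q$ to be large in terms of the Galois group. We prove the following theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $q$, every $d\ge2$, and every ramification type of degree $d$ and discriminant degree $b$, the number of isomorphism classes of extensions $L/\Fq(t)$ of that type is at most
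\[
q^{\,C(b+d)\log d/\log(2+b/d)}.
\]
\end{theorem}

For fixed $q$ this is $d^{o(b)}$ as soon as the root discriminant $q^{b/d}$ tends to infinity, however quickly $d$ grows. Since $C$ does not depend on $d$, we may also fix a curve and let the degree of the cover tend to infinity.

\begin{theorem}[Theorem \ref{thm:covers}]\label{thm:growth}
Let $X/\Fq$ be a curve of genus $g$ and gonality $\gamma$, let $S$ be a finite set of closed points, and put $\omega=g+\deg S+\gamma$. Let $a_m$ be the number of open subgroups of index $m$ in the arithmetic tame fundamental group $\pi_1^{t}(X\setminus S)$. Then
\[
\limsup_{m\to\infty}\frac{\log a_m}{\log m!}\ll\frac{\omega\log q}{\log(2+\omega/\gamma)}.
\]
\end{theorem}

Grothendieck's specialization theorem bounds the left side by $2g+\deg S$. For the projective line minus a set of degree $n$, Theorem \ref{thm:growth} replaces $n$ by $O(n/\log_q n)$. This has the same order as the largest possible number of \emph{closed} points in such a set when $n\ge q$.

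The uniformity also bears on the number of curves of genus $g$ over a fixed finite field, which de Jong and Katz \cite{dJK} bounded by $\exp(O(g\log g))$.

\begin{corollary}[Corollary \ref{cor:curves}]
Over a fixed finite field, the number of curves of genus $g$ and gonality $o(g)$ is $\exp(o(g\log g))$.
\end{corollary}

\begin{remark}
The special case of Theorem \ref{thm:main} in which $d$ is bounded contains Conjecture \ref{conj} for function fields; see Remark \ref{rmk:torsion}. We do not prove Conjecture \ref{conj} for number fields, and we improve no exponent there. The argument differentiates with respect to $t$, and we have no substitute for this over $\mathbb{Q}$.
\end{remark}

Suppose that one type contains too many fields. We reach a contradiction in three steps.
\begin{itemize}
\item In each field we take all tuples of $O(\log d)$ small integral elements. Reduction modulo one prime of degree $O(1+b/d)$ nearly separates the tuples of different fields (Lemma \ref{lem:matching}). Hence there is a congruence condition, too strong for a typical field of the family to satisfy, whose solutions in the whole family take every possible jet at a second prime.
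\item We construct one algebraic differential equation satisfied by all of these solutions. With $r$ derivatives, the local conditions produce a gain proportional to $1+\frac12+\cdots+\frac1r$. The price of treating every ordering of the $d$ sheets does not grow with $r$, and is only logarithmic in the number of orderings (Lemma \ref{lem:local}).
\item The equation holds with high multiplicity. This is incompatible with taking every jet at the second prime, although the residue field there is tiny compared with the degree of the equation.
\end{itemize}

The second step adapts the \emph{hidden derivative} interpolation that Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} introduced for list decoding Reed--Solomon codes; see also \cite{Jer26}. The weighted polynomials, the harmonic sum and the probabilistic estimate are modelled on the jet differentials of Green--Griffiths \cite{GG80} and Demailly \cite{Dem11}. Counting fields by tuples of small elements goes back to \cite{EV06}, and tuples of logarithmic length appear in \cite{Cou20,LOT22}. The random congruence is universal hashing \cite{CW79}, and the last step is the method of multiplicities \cite{DKSS13}.

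Section \ref{sec:algebraic} contains the algebraic lemmas, and Section \ref{sec:analytic} contains three counting estimates. In Section \ref{sec:hidden} we prove the local interpolation lemma. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and its consequences in Section \ref{sec:consequences}.

\section{Notations}
\noindent
$k$: the field $\Fq(t)$, with a fixed separable closure $k^{\sep}\supset\Fb(t)$\\
$T_a$: the local parameter $t-a$, or $1/t$ if $a=\infty$\\
$k_a$, $\OO_a$: the field $\Fb((T_a))$ and the ring $\Fb[[T_a]]$\\
$\iota_a$: a fixed $\Fb(t)$-embedding $k^{\sep}\to k_a^{\sep}$\\
$v$: the valuation on $k_a^{\sep}$ with $v(T_a)=1$; for a matrix or a polynomial, the least valuation of an entry or a coefficient\\
$\OO_L$: the integral closure of $\Fq[t]$ in $L$\\
$V_L(E)$: the $\Fq$-space of all $x\in\OO_L$ such that $t^{-E}x$ is integral above $\infty$\\
$D^{(l)}$: the $l$-th Hasse derivative with respect to $t$, defined by $f(t+Z)=\sum_l D^{(l)}f\cdot Z^l$

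\medskip
The Hasse derivatives extend continuously to $k_a$, where they preserve $\OO_a$. They extend uniquely to separable algebraic extensions, so they commute with $\iota_a$ and with Galois conjugation. A \emph{prime} is a monic irreducible polynomial in $\Fq[t]$. Curves are smooth, projective and geometrically connected, and gonality is taken over $\Fq$. Constants implied by $\ll$ are absolute.

\section{Algebraic Theory}\label{sec:algebraic}
In this section $L/k$ is a separable field extension of degree $d$ and discriminant degree $b$. If its constant field is $\mathbb{F}_{q^f}$, then $L\otimes_k\Fb(t)$ is a product of $f$ conjugate fields. Each has degree $d/f$ and discriminant degree $b/f$ over $\Fb(t)$.

\subsection{Small Elements}
\begin{lemma}\label{lem:RR}
Let $E\ge0$ be an integer and let $P\in\Fq[t]$ be nonzero.
\begin{enumerate}
\item A $k$-subspace of $L$ of dimension $j$ meets $V_L(E)$ in a space of $\Fq$-dimension at most $j(E+1)$.
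\item If $E\ge b/d$, then $\dim V_L(E)=d(E+1)-b/2$.
\item The map $V_L(E)\to\OO_L/P\OO_L$ is injective if $\deg P>E$, and surjective if $E-\deg P\ge b/d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking norms gives $V_L(-1)=0$. The integral closure of $\OO_{\PP^1}$ in $L$ is a vector bundle on $\PP^1$, and a $k$-subspace of dimension $j$ defines a subbundle of rank $j$. This subbundle is a sum of line bundles, all of degree at most $0$ because $V_L(-1)=0$. This proves (1).

Each geometric component has canonical degree $(b-2d)/f<Ed/f$, so (2) follows from Riemann--Roch. The kernel in (3) is $P\cdot V_L(E-\deg P)$, so (3) follows by counting dimensions.
\end{proof}

\subsection{Ramification Analysis}
Write $L\otimes_k k_a=\prod_w B_w$ as a product of fields. Let $e_w$ be the degree of $B_w/k_a$, let $\delta_w$ be its discriminant exponent, and put
\[
s_w=2\delta_w/e_w,\qquad \delta_a=\sum_w\delta_w .
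\]
Then $\sum_a\delta_a=b$. If $e_w=1$ then $s_w=0$. Otherwise $s_w\ge1$, because $\delta_w\ge e_w-1$. Choose a uniformizer $\varpi$ of $B_w$, and let $A_w=(\varphi(\varpi)^j)$ be the square matrix with rows indexed by the $k_a$-embeddings $\varphi:B_w\to k_a^{\sep}$ and columns indexed by $0\le j<e_w$.

\begin{lemma}\label{lem:ram}
We have $v(\det A_w)=\delta_w/2$, and for all $l\ge0$,
\[
v(D^{(l)}A_w)\ge-s_wl,\qquad v(D^{(l)}(A_w^{-1}))\ge-s_w(l+1).
\]
\end{lemma}
\begin{proof}
We may assume $e_w>1$. The powers $\varpi^j$ form an integral basis, which gives the determinant. Put $\OO_w=\Fb[[\varpi]]$ and write $T_a=g(\varpi)$ as a power series. The element $\eta=g'(\varpi)$ generates the different, so $v(\eta)=s_w/2$.

The Taylor homomorphism $\xi\mapsto\sum_l D^{(l)}\xi\cdot Z^l$ sends $T_a$ to $T_a+Z'$ with $Z'\in Z\OO_a[[Z]]$. It sends $\varpi$ to $\varpi+\eta Y$, where $Y$ is the series without constant term satisfying $g(\varpi+\eta Y)=T_a+Z'$. This equation reads
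\[
Z'/\eta^2=Y+\sum_{j\ge2}g_j\eta^{j-2}Y^j,\qquad g_j\in\OO_w .
\]
Inverting the series gives $Y\in\OO_w[[Z/\eta^2]]$. Hence $v(D^{(l)}\xi)\ge-s_wl$ for all $\xi\in\OO_w$, which is the first inequality.

The entries of $A_w^{-1}$ are conjugates of the trace-dual basis. That basis lies in $\eta^{-1}\OO_w\subset T_a^{-j}\OO_w$, where $j=\lceil s_w/2\rceil\le s_w$. Since $v(D^{(l)}T_a^{-j})\ge-j-l$ and $s_w\ge 1$, the Leibniz rule gives the second inequality.
\end{proof}

\begin{lemma}\label{lem:completion}
Let $\p$ be a prime. As $L$ ranges over a fixed ramification type of degree $d$, the algebra $L\otimes_k k_{\p}$ lies in at most $d!$ isomorphism classes.
\end{lemma}
\begin{proof}
The algebra corresponds to a homomorphism $\Gal(k_\p^{\sep}/k_\p)\to S_d$ up to conjugacy. The type fixes its restriction to inertia up to conjugacy. It remains to choose the image of one lift of Frobenius.
\end{proof}

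\subsection{Recognizing a Field from a Congruence}
The next lemma uses a prime whose degree does not grow with $d$. Comparing characteristic polynomials would require a prime about $d$ times as long.

\begin{lemma}\label{lem:matching}
Let $L,L'$ be separable field extensions of $k$ of degree $d$. Let $E\ge1$, and let $\h$ be a prime of degree $\Delta>12E$. Suppose that $\OO_L/\h\OO_L$ and $\OO_{L'}/\h\OO_{L'}$ are identified as $\Fq[t]$-algebras, and put
\[
U(j)=\{(x,x')\in V_L(j)\times V_{L'}(j): x\equiv x' \bmod \h\}.
\]
If $\dim_{\Fq}U(E)\ge\frac34d(E+1)$, then $L\simeq L'$ over $k$.
\end{lemma}
\begin{proof}
Let $\mathcal{M}(j)$ be the $k$-span of $U(j)$ in $L\times L'$. These spaces increase with $j$, and $\mathcal{M}(i)\mathcal{M}(j)\subset\mathcal{M}(i+j)$. By Lemma \ref{lem:RR}(3), both projections are injective on $U(\Delta-1)$. Lemma \ref{lem:RR}(1) then shows that $\dim U(\Delta-1)\le d\Delta$, and that the projections $\mathcal{M}_1\subset L$ and $\mathcal{M}_2\subset L'$ of $\mathcal{M}(E)$ have $k$-dimension at least $3d/4$.

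Choose a $k$-basis of $\mathcal{M}(4E)$ inside $U(4E)$. Multiplying it by $t^i$ for $0\le i<\Delta-4E$ gives $\Fq$-independent elements of $U(\Delta-1)$. Therefore
\begin{equation}\label{eqn:doubling}
\dim_k\mathcal{M}(4E)\le\frac{d\Delta}{\Delta-4E}<\frac{3d}{2}.
\end{equation}
Suppose that $(0,z)\in\mathcal{M}(3E)$ with $z\ne0$. Then the first projection of $\mathcal{M}(4E)$ has kernel containing $0\times z\mathcal{M}_2$ and image containing $\mathcal{M}_1$, contrary to (\ref{eqn:doubling}). By symmetry $\mathcal{M}(3E)$ contains no nonzero $(z,0)$ either. So $\mathcal{M}(E)$ is the graph of an injective $k$-linear map $\psi_0:\mathcal{M}_1\to L'$, and $\psi_0$ preserves all homogeneous polynomial relations over $k$ of degree at most $3$.

Since $\dim\mathcal{M}_1>d/2$, every element of $L$ is a quotient $x/x_0$ with $x,x_0\in\mathcal{M}_1$. Put $\psi(x/x_0)=\psi_0(x)/\psi_0(x_0)$. After clearing denominators, an equality of two such quotients is a quadratic relation, and an equality $\lambda_1+\lambda_2=\lambda_3$ or $\lambda_1\lambda_2=\lambda_3$ among three of them is a cubic relation. Thus $\psi:L\to L'$ is a well-defined homomorphism of $k$-algebras. It is an isomorphism because both are fields of degree $d$.
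\end{proof}

\section{Analytic Theory}\label{sec:analytic}
Fix positive integers $N$ and $r$, and let $\rho$ be a large integer. Throughout the paper, $o(1)$ refers to $\rho\to\infty$ with all other data fixed. For $\alpha=(\alpha_{ij})\in\mathbb{Z}_{\ge0}^{N\times r}$, put
\[
\mathrm{wt}(\alpha)=\sum_{i=1}^N\sum_{j=1}^r j\alpha_{ij},\qquad \deg_i\alpha=\sum_{j=1}^r\alpha_{ij}.
\]
We set
\[
W=(Nr+1)\rho,\qquad \A=\{\alpha:\mathrm{wt}(\alpha)\le W\},\qquad H=\sum_{j=1}^r\frac1j .
\]
The first lemma says that $\deg_i\alpha$ is typically near $\rho H$, with fluctuations only of order $\rho$.

\begin{lemma}\label{lem:concentration}
Let $\lambda_1,\dots,\lambda_N\in[-1,1]$, with at most $\nu$ of them nonzero, and put
\[
Z(\alpha)=\frac1\rho\Big(W-\mathrm{wt}(\alpha)+\sum_i\lambda_i(\rho H-\deg_i\alpha)\Big).
\]
Then for every real $\kappa$,
\[
\frac1{|\A|}\sum_{\alpha\in\A}\max(Z(\alpha)-\kappa,0)\le2\exp\Big(\frac{\nu-\kappa}2\Big)+o(1).
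\]
\end{lemma}
\begin{proof}
Put $X_{ij}=j\alpha_{ij}/\rho$ and $X_0=(W-\mathrm{wt}(\alpha))/\rho$, so that
\[
Z=X_0+\sum_{i,j}\frac{\lambda_i}{j}(1-X_{ij}).
\]
As $\rho\to\infty$, the vector $X$ equidistributes on the simplex of $Nr+1$ nonnegative numbers with sum $Nr+1$. Let $\xi$ be a vector of $Nr+1$ independent exponential variables of mean $1$. Rescaling $\xi$ to have sum $Nr+1$ gives a uniform point $X$ of this simplex, independent of the sum of the coordinates of $\xi$. Hence $\mathbb{E}[\xi\mid X]=X$, and Jensen's inequality gives
\[
\mathbb{E}\exp(Z/2)\le2\prod_{i,j}\frac{\exp(\lambda_i/2j)}{1+\lambda_i/2j}\le2\exp\Big(\sum_{i,j}\frac{\lambda_i^2}{4j^2}\Big)\le2\exp(\nu/2).
\]
Here we used $x-\log(1+x)\le x^2$ for $|x|\le1/2$. Finally, $\max(x,0)\le\exp(x/2)$ for all real $x$.
\end{proof}

\begin{lemma}\label{lem:hash}
Let $\mathbb{F}$ be a finite field with $|\mathbb{F}|\ge3$, and let $1\le M\le N$. Let $S_1,\dots,S_J\subset\mathbb{F}^N$ each have at least $4J|\mathbb{F}|^M$ elements. Then some affine subspace of codimension $M$ meets every $S_i$.
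\end{lemma}
\begin{proof}
Choose an affine map $\mathbb{F}^N\to\mathbb{F}^M$ uniformly at random. Its values at distinct points are uniform and pairwise independent. By Chebyshev's inequality, it has no zero in $S_i$ with probability at most $|\mathbb{F}|^M/|S_i|\le1/(4J)$. Its linear part fails to be surjective with probability at most $\sum_{i<M}|\mathbb{F}|^{i-N}<1/2$. So some surjective affine map has a zero in every $S_i$, and we take its zero set.
\end{proof}

The multiplicity of a polynomial at a point is the least total order of a partial Hasse derivative that does not vanish there.

\begin{lemma}[\cite{DKSS13}]\label{lem:SZ}
Let $G$ be a nonzero polynomial in $j$ variables over a field, and let $S$ be a finite subset of that field. The sum of the multiplicities of $G$ at the points of $S^j$ is at most $|S|^{j-1}\deg G$.
\end{lemma}

\section{Hidden Derivatives Revisited}\label{sec:hidden}
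For a ring $R$, let $\mathcal{P}(R)$ be the $R$-span of the monomials $Y^{\alpha}$, $\alpha\in\A$, in variables $Y_{ij}$. Write $Y_j$ for the column $(Y_{ij})_{i\le N}$. The \emph{jet} of a column $y$ of length $N$ is
\[
\mathbf{j}y=(y,D^{(1)}y,\dots,D^{(r-1)}y),
\]
so that $F(\mathbf{j}y)$ is obtained by putting $Y_j=D^{(j-1)}y$.

Let $K/k_a$ be a finite separable extension, and let $A\in\GL_N(K)$ and $z\in K^N$. For $F\in\mathcal{P}(K)$, define $F^{A,z}(U)$ by the substitution
\begin{equation}\label{eqn:subst}
Y_j=D^{(j-1)}z+\sum_{l=0}^{j-1}(D^{(l)}A)\,U_{j-l}.
\end{equation}
It does not increase weights, so $F^{A,z}\in\mathcal{P}(K)$. By the Leibniz rule,
\[
F(\mathbf{j}(z+Au))=F^{A,z}(\mathbf{j}u).
\]
The substitutions compose in the same way as the affine maps $u\mapsto z+Au$. In particular (\ref{eqn:subst}) is invertible, and the inverse of its linear part is the substitution attached to $A^{-1}$.

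\begin{definition}
The pair $(A,z)$ is \emph{$(s,\nu)$-bounded}, where $s\ge1$, if
\[
z\in\OO_a^N,\qquad v(A^{-1})\ge-s,\qquad v(D^{(l)}A)\ge-s(l+1)\quad\text{for all } l\ge0,
\]
and at most $\nu$ elementary divisors of $A$ have nonzero valuation.
\end{definition}

\begin{lemma}\label{lem:local}
Let $\mathcal{W}$ be an $\Fb$-vector space and let $\Pi$ be a finite set. For each $\pi\in\Pi$, let $(A_\pi,z_\pi)$ be an $(s,\nu)$-bounded pair over $K$, and let $F\mapsto F_\pi$ be an $\Fb$-linear map $\mathcal{W}\to\mathcal{P}(K)$ with $v(F_\pi)\ge\mu$ for all $F$. Suppose that
\[
\kappa\ge\nu+2\log\big(|\Pi|\,[K:k_a]\big).
\]
Then the $F\in\mathcal{W}$ satisfying
\begin{equation}\label{eqn:target}
v\big((F_\pi)^{A_\pi,z_\pi}\big)\ge\mu+\rho H\,v(\det A_\pi)-3s\kappa\rho\qquad\text{for all }\pi\in\Pi
\end{equation}
form a subspace of codimension at most $(6s+o(1))\rho|\A|$. The term $o(1)$ does not depend on $\mathcal{W}$, on $\mu$ or on the linear maps.
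\end{lemma}
\begin{proof}
Fix $\pi$ and write $(A,z)=(A_\pi,z_\pi)$. Translation by the integral vector $\mathbf{j}z$ preserves $\mathcal{P}(K)$ and $v$, so we may assume $z=0$. Write $A=P\diag(\theta_1,\dots,\theta_N)P'$, with $P,P'$ invertible over the valuation ring of $K$. The numbers $a_i=v(\theta_i)$ lie in $[-s,s]$, at most $\nu$ of them are nonzero, and their sum is $v(\det A)$.

The changes of variables $\tilde Y_j=P^{-1}Y_j$ and $\tilde U_j=P'U_j$ preserve $\mathcal{P}(K)$ and $v$. In these variables (\ref{eqn:subst}) becomes
\[
\tilde Y_{ij}=\theta_i\tilde U_{ij}+\sum_{l=1}^{j-1}\sum_{i'}c_{ii'l}\,\tilde U_{i',j-l},\qquad v(c_{ii'l})\ge-s(l+1)\ge a_{i'}-3sl .
\]
So every occurrence of $\tilde U_{i'j'}$ in $\tilde Y_{ij}$ has a coefficient of valuation at least $a_{i'}-3s(j-j')$. All monomials of $F_\pi$ have weight at most $W$. It follows that the coefficient of $\tilde U^\alpha$ in $(F_\pi)^{A,0}$ has valuation at least
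\begin{equation}\label{eqn:automatic}
\mu+\sum_ia_i\deg_i\alpha-3s(W-\mathrm{wt}(\alpha)).
\end{equation}
The right side of (\ref{eqn:target}) exceeds (\ref{eqn:automatic}) by $3s\rho(Z(\alpha)-\kappa)$, where $Z$ is the function of Lemma \ref{lem:concentration} with $\lambda_i=a_i/(3s)$.

The residue field of $K$ is $\Fb$. Raising the valuation of one coefficient by $x>0$ therefore takes at most $[K:k_a]x+1$ linear conditions over $\Fb$. By Lemma \ref{lem:concentration}, the number of conditions needed for this $\pi$ is at most
\[
\Big(6s[K:k_a]\exp\Big(\frac{\nu-\kappa}{2}\Big)+o(1)\Big)\rho|\A|\le\Big(\frac{6s}{|\Pi|}+o(1)\Big)\rho|\A| .
\]
Summing over $\pi$ proves the lemma.
\end{proof}

\section{Prescribed Ramification}\label{sec:main}
In this section we prove Theorem \ref{thm:main}. Fix a ramification type of degree $d\ge2$ and discriminant degree $b$.

\subsection{Parameters}
Let $n_0$ be a sufficiently large absolute integer, and put
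\begin{gather*}
n=\lceil b/d\rceil+n_0,\qquad r=\lceil n^{1/3}\rceil,\qquad c=14\lceil\log d\rceil,\qquad N=cd,\qquad M=N/14,\\
E=10n,\qquad \chi=d(E+1)-\frac b2,\qquad \Delta=\Big\lceil\frac{c\chi+1000\,nN/H}{M}\Big\rceil .
\end{gather*}
Since $H\ge\frac13\log n$, we can choose $n_0$ so that $H\ge1000$ and $6r^2+4\le n$. We have $b\le dn$ and $9.5n\le\chi/d\le10n+1$, so
\begin{equation}\label{eqn:Delta}
12E<\Delta\le170n .
\end{equation}
Choose primes $\p$ and $\h$ of degrees $2r$ and $\Delta$, with residue fields $\mathbb{F}_\p$ and $\mathbb{F}_\h$. They are allowed to ramify. Put
\[
J=q^{2r^2N},\qquad \Phi=8J^2q^{M\Delta-c\chi}.
\]
Then $\log_q(\Phi J)\le3+6r^2N+1000nN/H+M$, and hence
\begin{equation}\label{eqn:Phi}
\Phi J\le q^{2nN},\qquad \log_q\Phi\ll\frac{nN}{\log n}.
\end{equation}

\begin{theorem}\label{thm:core}
Fewer than $\Phi$ pairwise non-isomorphic fields of the given type can have the same completions at $\p$ and at $\h$.
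\end{theorem}

By Lemma \ref{lem:completion}, this bounds the number of fields of the given type by $(d!)^2\Phi$. Since $\log_q d!\ll N$ and
\[
\frac{nN}{\log n}\ll\frac{(b+d)\log d}{\log(2+b/d)},
\]
Theorem \ref{thm:main} follows.

For the rest of the section, suppose that $\mathcal{F}$ is a family of $\Phi$ fields contradicting Theorem \ref{thm:core}. Identify their completions with fixed algebras $B_\p$ and $B_\h$, and fix an integral basis of each of these algebras. A tuple $x\in V_L(E)^c$ then has $N$ integral coordinates at $\p$, and $N$ integral coordinates at $\h$.

\subsection{Choosing a Congruence}
\begin{lemma}\label{lem:slice}
There is an affine subspace $\Theta\subset\mathbb{F}_\h^N$ of codimension $M$ such that the set
\[
\mathcal{Z}=\{(L,x):L\in\mathcal{F},\ x\in V_L(E)^c,\ x\bmod\h\in\Theta\}
\]
represents each of the $J$ residue classes of coordinate vectors modulo $\p^r$.
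\end{lemma}
\begin{proof}
For a class $\xi$ modulo $\p^r$, let $S_{L,\xi}\subset\mathbb{F}_\h^N$ be the set of reductions modulo $\h$ of the tuples $x\in V_L(E)^c$ in that class. Since $E-2r^2\ge b/d$ and $\Delta>E$, Lemma \ref{lem:RR} gives $|S_{L,\xi}|=q^{c\chi}/J$.

If $L\ne L'$, then Lemma \ref{lem:matching} shows that the images of $V_L(E)$ and $V_{L'}(E)$ modulo $\h$ meet in dimension less than $\frac34d(E+1)\le\chi-2dn$. Hence $|S_{L,\xi}\cap S_{L',\xi}|\le q^{c\chi-2nN}$. By (\ref{eqn:Phi}),
\[
\Big|\bigcup_{L\in\mathcal{F}}S_{L,\xi}\Big|\ge\frac{\Phi q^{c\chi}}{J}-\frac{\Phi^2}{2}q^{c\chi-2nN}\ge\frac{\Phi q^{c\chi}}{2J}=4J|\mathbb{F}_\h|^M .
\]
Now apply Lemma \ref{lem:hash} to these $J$ unions.
\end{proof}

Given $(L,x)\in\mathcal{Z}$ and any numbering $\sigma_1,\dots,\sigma_d$ of the $k$-embeddings $L\to k^{\sep}$, we call
\[
y=(\sigma_i(x_j))_{i\le d,\ j\le c}\in(k^{\sep})^N
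\]
an \emph{admissible vector}. The coordinate $\sigma_i(x_j)$ is said to lie on \emph{sheet} $i$. Galois conjugation only renumbers the sheets, so it preserves admissibility. A $k$-embedding $\varphi:L\to k_a^{\sep}$ passes through one factor $B_w$ of $L\otimes_kk_a$, and we put $s(\varphi)=s_w$. Put $\varepsilon_a=1$ if $a$ is a root of $\h$, and $\varepsilon_a=0$ otherwise.

\subsection{The Auxiliary Polynomial}
\begin{lemma}\label{lem:aux}
For all large $\rho$, there are a nonzero $F\in\mathcal{P}(\Fb[t])$ and real numbers $\mu_a$, almost all zero, with
\[
\sum_{a\in\PP^1(\Fb)}\mu_a\ge300\rho nN
\]
and with the following property. For each admissible $y$ and each $a$, one can write $\iota_ay=z+Au$ with $u\in\OO_a^N$, in such a way that
\begin{enumerate}
\item $v(F^{A,z})\ge\mu_a$;
\item for $0\le l<r$, the columns of $D^{(l)}(A^{-1})$ belonging to sheet $i$ have valuation at least $-r(s(\iota_a\sigma_i)+\varepsilon_a)$.
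\end{enumerate}
\end{lemma}
\begin{proof}
Put $B=(24b+6E+6\Delta+1)\rho$. We begin with the space of all $F\in\mathcal{P}(\Fb[t])$ of degree at most $B$ in $t$, which has dimension $(B+1)|\A|$. Its elements have valuation at least $-B$ at $\infty$, and at least $0$ elsewhere.

For each $a$, identify all the algebras $L\otimes_kk_a$ with one algebra $B_a$. When $a$ is a root of $\h$, use the identifications induced by those with $B_\h$. An admissible vector assigns a sheet to each of the $d$ embeddings $B_a\to k_a^{\sep}$, and we call this bijection its \emph{placement}.

At each $a$ we pass from $\iota_ay$ to an integral vector $u$ by a sequence of affine substitutions. For each substitution we apply Lemma \ref{lem:local}, taking $F_\pi$ to be the polynomial produced by the preceding substitutions and $\mu$ to be the bound already secured. A step is omitted at points where it does not apply.

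\medskip\noindent
\emph{Step 1: the pole.} At $a=\infty$, substitute the scalar matrix $t^E$. This is $(E,N)$-bounded over $k_\infty$. We take $|\Pi|=1$ and $\kappa=N$. The bound on the valuation changes by
\[
-\rho HNE-3EN\rho,
\]
and we impose at most $(6E+o(1))\rho|\A|$ conditions. After this step, at every $a$, the current vector consists of the conjugates of $c$ integral elements of $B_a$.

\medskip\noindent
\emph{Step 2: ramification.} A ramified factor $B_w$ of $B_a$ has \emph{level} $h\ge0$ if $2^{h-1}<s_w\le2^h$. Let $d_h$ be the total degree of the factors of level $h$, and put $d_{\ge h}=\sum_{h'\ge h}d_{h'}$. Then
\begin{equation}\label{eqn:levels}
\sum_h2^hd_h\le\sum_w2s_we_w=4\delta_a,\qquad \sum_h2^hd_{\ge h}\le8\delta_a .
\end{equation}
We treat the nonempty levels in decreasing order.

For each $w$ of level $h$ and each of the $c$ elements, the coordinates on the sheets assigned to $w$ form a vector in $A_w\OO_a^{e_w}$. We substitute the block matrix that equals $A_w$ on each such block and is the identity elsewhere. By Lemma \ref{lem:ram} it is $(2^h,cd_h)$-bounded, and its determinant has valuation $\frac c2\sum\delta_w$, summed over the $w$ of level $h$.

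The substitutions up to and including this one depend only on the placement of the $d_{\ge h}$ embeddings of level at least $h$. Let $\Pi$ be the set of these partial placements, and let $K$ be generated by the images of those embeddings. Both $|\Pi|$ and $[K:k_a]$ are at most $d^{d_{\ge h}}$. Since $c\ge14\log d$, we may take $\kappa=2cd_{\ge h}$.

By (\ref{eqn:levels}), all levels together raise the bound on the valuation by at least
\[
\tfrac12\rho Hc\,\delta_a-48c\,\delta_a\rho,
\]
and impose at most $(24\delta_a+o(1))\rho|\A|$ conditions. The current vector now lies in $\OO_a^N$.

\medskip\noindent
\emph{Step 3: the congruence.} Let $a$ be a root of $\h$. The current vector lists the coordinates of $x$ in an integral basis of $B_a$. It differs from the coordinate vector in the fixed basis of $B_\h$ by a matrix in $\GL_N(\OO_a)$ depending only on the placement. Since $x\bmod\h\in\Theta$, the current vector lies in
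\[
z+P\diag(\underbrace{T_a,\dots,T_a}_{M},1,\dots,1)\,\OO_a^N,
\]
where $z\in\OO_a^N$ and $P\in\GL_N(\OO_a)$ depend only on the placement. This substitution is $(1,M)$-bounded. Let $\Pi$ be the set of all $d!$ placements, and let $K$ be the splitting field of $B_a$. Since $M+4\log d!\le N$, we may take $\kappa=N$. The bound on the valuation changes by
\[
\rho HM-3N\rho,
\]
and we impose at most $(6+o(1))\rho|\A|$ conditions.

\medskip
In total we have imposed at most $(24b+6E+6\Delta+o(1))\rho|\A|$ conditions. For large $\rho$ a nonzero $F$ survives. Let $\mu_a$ be the final bound at $a$, and let $(A,z)$ be the composite substitution. Then (1) holds, and
\[
\sum_a\mu_a\ge\rho H\Big(M\Delta-NE+\frac{cb}2\Big)-(48cb+3EN+3N\Delta)\rho-B .
\]
Since $c\chi=NE+N-cb/2$, the definition of $\Delta$ shows that the first term is at least $1000\rho nN$. By (\ref{eqn:Delta}), together with $cb\le nN$ and $N\ge28$, the two subtracted terms are at most $588\rho nN$ and $41\rho nN$. This gives the stated lower bound.

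It remains to check (2). Write $A^{-1}=A_3^{-1}A_2^{-1}A_1^{-1}$ according to the three steps. The scalar $A_1^{-1}$ has integral derivatives. By Lemma \ref{lem:ram}, the columns of $D^{(l)}(A_2^{-1})$ on sheet $i$ have valuation at least $-(l+1)s(\iota_a\sigma_i)$. Finally, $v(D^{(l)}(A_3^{-1}))\ge-(l+1)\varepsilon_a$. Now (2) follows from the Leibniz rule.
\end{proof}

\subsection{Vanishing with Multiplicity}
\begin{lemma}\label{lem:vanish}
For every admissible $y$, the polynomial $F$ has multiplicity greater than $\rho N/r$ at $\mathbf{j}y$.
\end{lemma}
\begin{proof}
Let $\beta$ be a multi-index of total order $|\beta|\le\rho N/r$, and let $\beta_i$ be its total order in the variables on sheet $i$. Let $\theta\in k^{\sep}$ be the coefficient of $Y^\beta$ in $F(\mathbf{j}y+Y)$. We must show that $\theta=0$.

Let $\Gamma$ be the Galois group of a finite Galois extension of $\Fb(t)$ containing all $\sigma_i(L)$. For $\tau\in\Gamma$ and $a\in\PP^1(\Fb)$, apply Lemma \ref{lem:aux} to $\tau y$. We get
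\[
F(\mathbf{j}(\iota_a\tau y)+Y)=F^{A,z}(\mathbf{j}u+U),\qquad U_j=\sum_{l<j}D^{(l)}(A^{-1})\,Y_{j-l}.
\]
The jet $\mathbf{j}u$ is integral, and $\tau$ fixes the coefficients of $F$. Properties (1) and (2) therefore give
\begin{equation}\label{eqn:val}
v(\iota_a\tau\theta)\ge\mu_a-r\sum_{i=1}^d\beta_i\big(s(\iota_a\tau\sigma_i)+\varepsilon_a\big).
\end{equation}

Fix $i$. The embedding $\sigma_i$ passes through one factor of $L\otimes_k\Fb(t)$, of degree $d/f$ and discriminant degree $b/f$. As $\tau$ varies, $\iota_a\tau\sigma_i$ runs uniformly through the embeddings of that factor into $k_a^{\sep}$. Exactly $e_w$ of them pass through a given completion $B_w$ of the factor, and $e_ws_w=2\delta_w$. Hence
\[
\sum_a\frac1{|\Gamma|}\sum_{\tau\in\Gamma}s(\iota_a\tau\sigma_i)=\frac{2b/f}{d/f}\le2n .
\]
Averaging (\ref{eqn:val}) over $\tau$ and summing over $a$, we obtain
\[
\frac1{|\Gamma|}\sum_a\sum_{\tau\in\Gamma}v(\iota_a\tau\theta)\ge300\rho nN-r|\beta|(2n+\Delta)\ge128\rho nN>0 .
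\]
If $\theta$ were nonzero, the left side would vanish by the product formula applied to its norm.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $a$ be a root of $\p$. It determines an embedding $k_\p\to k_a$ and identifies $\mathbb{F}_\p$ with $\Fq(a)$. Let $\varphi_1,\dots,\varphi_d:B_\p\to k_a^{\sep}$ be the homomorphisms extending this embedding. Evaluating them on the fixed integral basis gives an invertible $d\times d$ matrix. Let $A_0$ be the direct sum of $c$ copies of it.

For $(L,x)\in\mathcal{Z}$, number the embeddings of $L$ so that $\iota_a\sigma_i=\varphi_i|_L$. The resulting admissible vector satisfies $\iota_ay=A_0u$, where $u$ is the coordinate vector of $x$ at $\p$. The polynomial $G=F^{A_0,0}$ is nonzero, has total degree at most $W$, and does not depend on $(L,x)$. By Lemma \ref{lem:vanish}, it has multiplicity greater than $\rho N/r$ at every such $\mathbf{j}u$.

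Scale $G$ so that $v(G)=0$, and let $\overline G$ be its reduction. This is a nonzero polynomial over $\Fb$, and multiplicities do not decrease under reduction. The map
\[
\Fq[t]/\p^r\longrightarrow\mathbb{F}_\p^{\,r},\qquad P\longmapsto\big((D^{(l)}P)(a)\big)_{0\le l<r},
\]
is injective, hence bijective. By Lemma \ref{lem:slice}, the reductions of the jets $\mathbf{j}u$ therefore fill $\mathbb{F}_\p^{Nr}$. Lemma \ref{lem:SZ} now gives
\[
\frac{\rho N}{r}<\frac{W}{|\mathbb{F}_\p|}\le\frac{2Nr\rho}{4^r}\le\frac{\rho N}{r},
\]
a contradiction. This proves Theorem \ref{thm:core}, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Covers and Curves}\label{sec:consequences}
\subsection{Subgroup Growth}
Theorem \ref{thm:growth} follows from the next statement by letting $m\to\infty$.

\begin{theorem}\label{thm:covers}
In the notation of Theorem \ref{thm:growth}, for every $m\ge1$ we have
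\[
\log a_m\ll m\log(2m\gamma)\cdot\frac{\omega\log q}{\log(2+\omega/\gamma)} .
\]
\end{theorem}
\begin{proof}
We may assume $m\ge2$. A nonconstant map $X\to\PP^1$ of least degree is separable, so $K=\Fq(X)$ is a separable extension of $k$ of degree $\gamma$. An open subgroup of index $m$ gives an extension $L/K$ of degree $m$, tamely ramified above $S$ and unramified elsewhere. A $K$-isomorphism class arises from at most $m$ subgroups, and a $k$-isomorphism class gives at most $\gamma$ classes over $K$. Over $k$ we have
\[
d=m\gamma,\qquad b\le m(2g-2+2\gamma+\deg S)\le2m\omega .
\]
The function $(x+1)/\log(2+x)$ is increasing for $x\ge0$. So Theorem \ref{thm:main} gives the required bound within each ramification type.

A tame \'etale algebra over $\Fb((T))$ is determined by the degrees of its factors. The type of $L/k$ is therefore determined by one partition of $m$ for each closed point of $S$, and at most $2^{m|S|}$ types occur. It remains to show that
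\[
|S|\ll\frac{\omega\log q}{\log(2+\omega/\gamma)}.
\]
If $\omega/\gamma<q^2$, this follows from $|S|\le\omega$. Otherwise put $j=\lfloor\frac12\log_q(\omega/\gamma)\rfloor\ge1$. The curve $X$ has at most $3\gamma q^j$ closed points of degree at most $j$. Hence $|S|\le3\sqrt{\omega\gamma}+\omega/j$, which suffices.
\end{proof}

\begin{remark}\label{rmk:torsion}
Take $S=\emptyset$. By class field theory there are at least $|\Cl_K[\ell]|$ continuous homomorphisms $\pi_1(X)\to\mathbb{Z}/\ell\mathbb{Z}$, and at most $\ell$ of them share a kernel. Thus $|\Cl_K[\ell]|\le\ell\sum_{m\mid\ell}a_m$. For fixed $q$, $\ell$ and $\gamma$, Theorem \ref{thm:covers} gives
\[
|\Cl_K[\ell]|\le\exp\big(O(g/\log g)\big),
\]
which implies Conjecture \ref{conj} for function fields. For odd $q$ and $\ell=\gamma=2$, this order of magnitude is attained by $y^2=t^{q^j}-t$, by genus theory. So the denominator $\log(2+b/d)$ in Theorem \ref{thm:main} cannot be replaced by a function of faster growth. We make no claim that the factor $\log d$ is sharp.
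\end{remark}

\subsection{Curves of Sublinear Gonality}
\begin{lemma}\label{lem:types}
For given $d$ and $b$, at most $q^{7b}$ ramification types occur.
\end{lemma}
\begin{proof}
To a ramified place of $L$, attach the place of $k$ below it and the corresponding extension of local fields. The multiset of these data determines the type. Suppose the place of $k$ has degree $i$, the relative residue degree is $f$, and the different exponent is $\delta$. Then the datum contributes $j=if\delta$ to $b$.

Serre's mass formula \cite{Ser78} states that over a local field with residue field of size $Q$, we have $\sum Q^{-(\delta-e+1)}=e$, where the sum runs over the totally ramified extensions of degree $e$ in a separable closure. Over a given place of $k$, the number of data with given $f$ and $\delta$ is therefore at most
\[
\sum_{e\ge2}e\,q^{if(\delta-e+1)}\le3q^{j}.
\]
There are at most $2q^i$ places of degree $i$. So at most $6j^2q^{2j}\le q^{6j}$ data contribute exactly $j$. Summing over the at most $2^b$ compositions of $b$ gives the lemma.
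\end{proof}

\begin{corollary}\label{cor:curves}
Let $g\ge2$ and $2\le\gamma\le2g$. The number $\mathcal{N}$ of isomorphism classes of curves over $\Fq$ of genus $g$ and gonality at most $\gamma$ satisfies
\[
\log_q\mathcal{N}\ll g+\frac{g\log\gamma}{\log(2+g/\gamma)} .
\]
\end{corollary}
\begin{proof}
The function field of such a curve is a separable extension of $k$ of some degree $d$ with $2\le d\le\gamma$, and $b=2g-2+2d$. Then $b+d\le8g$ and $b/d\ge g/\gamma$. Multiply the bounds of Theorem \ref{thm:main} and Lemma \ref{lem:types}, and sum over $d$.
\end{proof}

\begin{thebibliography}{BCPZZ26}

\bibitem[BCPZZ26]{BCPZZ26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem[BS96]{BS96} A. Brumer and J. H. Silverman, \emph{The number of elliptic curves over $\mathbb{Q}$ with conductor $N$}, Manuscripta Math. 91 (1996).

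\bibitem[CW79]{CW79} J. L. Carter and M. N. Wegman, \emph{Universal classes of hash functions}, J. Comput. System Sci. 18 (1979).

\bibitem[Cou20]{Cou20} J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. 192 (2020).

\bibitem[dJK]{dJK} A. J. de Jong and N. M. Katz, \emph{Counting the number of curves over a finite field}, unpublished note.

\bibitem[Dem11]{Dem11} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).

\bibitem[Duk98]{Duk98} W. Duke, \emph{Bounds for arithmetic multiplicities}, Proceedings of the International Congress of Mathematicians, Vol. II (Berlin, 1998).

\bibitem[DKSS13]{DKSS13} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).

\bibitem[ETW17]{ETW17} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

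\bibitem[EV06]{EV06} J. S. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. 163 (2006).

\bibitem[EV07]{EV07} J. S. Ellenberg and A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007).

\bibitem[EVW16]{EVW16} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\bibitem[FSW26]{FSW26} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem[GG80]{GG80} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

\bibitem[Jer26]{Jer26} F. G. Jeronimo, \emph{Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes}, arXiv:2609.05870.

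\bibitem[LOT22]{LOT22} R. J. Lemke Oliver and F. Thorne, \emph{Upper bounds on number fields of given degree and bounded discriminant}, Duke Math. J. 171 (2022).

\bibitem[Liu26]{Liu26} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[Ope26]{Ope26} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.

\bibitem[PTW21]{PTW21} L. B. Pierce, C. L. Turnage-Butterbaugh and M. M. Wood, \emph{On a conjecture for $\ell$-torsion in class groups of number fields: from the perspective of moments}, Math. Res. Lett. 28 (2021).

\bibitem[Ser78]{Ser78} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).

\bibitem[Wan20a]{Wan20a} J. Wang, \emph{Pointwise bound for $\ell$-torsion in class groups: elementary abelian extensions}, arXiv:2001.03077.

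\bibitem[Wan20b]{Wan20b} J. Wang, \emph{Pointwise bound for $\ell$-torsion in class groups II: nilpotent extensions}, arXiv:2006.10295.

\bibitem[Zha05]{Zha05} S.-W. Zhang, \emph{Equidistribution of CM-points on quaternion Shimura varieties}, Int. Math. Res. Not. (2005).

\end{thebibliography}

\end{document}
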